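\documentclass[twoside,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\TT}{\mathcal{T}}
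\newcommand{\Spc}{\mathcal{S}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\Com}{\mathrm{Com}}
\newcommand{\Cob}{\boldsymbol{\Omega}}
\newcommand{\rCob}{\overline{\boldsymbol{\Omega}}}
\newcommand{\Br}{\mathbf{B}}
\newcommand{\fh}{\mathsf{Coalg}^{\mathrm{fh}}_{\mathcal{E}}}
\newcommand{\sSet}{\mathsf{sSet}}
\newcommand{\cC}{\mathrm{cCAlg}_{\mathbb{F}}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\coEnd}{\mathrm{coEnd}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Pt}{\mathrm{Pt}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[The $E_\infty$-coalgebra of chains and arbitrary fundamental groups]{The $E_\infty$-coalgebra of chains as a model for spaces with arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorems of Quillen and Mandell on algebraic models for rational and $p$-adic homotopy types to all connected spaces, with no hypothesis on the fundamental group and no finite type hypothesis. The models are dg coalgebras over the Barratt--Eccles operad that satisfy a conilpotence condition, called finite height, and their weak equivalences are detected by the cobar functor. Over any field, we show that the cobar construction identifies the homotopy theory of these coalgebras with that of homotopy coherent cocommutative bialgebras. Over $\Q$, and over separably closed fields of positive characteristic, we deduce that the normalized chains functor is homotopically full and faithful on pointed connected spaces, taken up to maps which are isomorphisms on fundamental groups and on the homology of universal covers. We also characterize its essential image. The main combinatorial input is that the Barratt--Eccles operad is obtained from the associative operad by freely attaching cells.
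\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Quillen \cite{Qu} and Sullivan \cite{Su} described simply connected rational homotopy types by differential graded (dg) coalgebras and algebras. Mandell \cite{Ma} did the same for nilpotent $p$-adic homotopy types of finite type, using the $E_\infty$-algebra of cochains over $\overline{\F}_p$. Bachmann and Burklund \cite{BB} removed the finite type hypothesis by passing to homotopy coherent coalgebras, and Petersen, Roca i Lucio and Yalin \cite{PRY} showed that these are modeled by dg coalgebras over a cofibrant operad. In all of these theories, a space is encoded by a chain complex with multilinear operations, up to quasi-isomorphism. Some restriction on the fundamental group is then unavoidable, since an acyclic space has the same model as a point.

\smallskip

Rivera and Zeinalian \cite{RZ} proposed to remove this restriction by keeping the $E_\infty$-coalgebra of chains and changing the weak equivalences to the \emph{cobar equivalences}, the maps which become quasi-isomorphisms under the cobar functor. The analogous program for \emph{simplicial} cocommutative coalgebras over a field $\F$ was carried out by Rivera, Wierstra and Zeinalian \cite{RWZ} and by Raptis and Rivera \cite{RR}. The relevant maps of spaces are the \emph{$\pi_1$-$\F$-equivalences}, which induce isomorphisms on fundamental groups and on the $\F$-homology of universal covers. For algebraically closed $\F$, it is shown in \cite{RR} that spaces up to $\pi_1$-$\F$-equivalence embed fully faithfully in simplicial coalgebras. The proof follows Goerss \cite{Go}. It uses that a simplicial set sits inside its simplicial coalgebra of chains as the set-like elements, and that these elements span a natural retract of any simplicial cocommutative coalgebra. Nothing of this kind is available for coalgebras over a dg operad.

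\smallskip

In this article we carry out the program for $E_\infty$-coalgebras, rationally and at each prime. We prove both an embedding theorem and a characterization of the image. The model of a reduced Kan complex is simply its normalized chain complex, with the action of the Barratt--Eccles operad $\E$ defined by Berger and Fresse \cite{BF}. In contrast to the rational theory of \cite{GHT}, the fundamental group is not supplied as separate data.

\smallskip

One has to specify which coalgebras are allowed. The operations of an $E_\infty$-coalgebra give formulas for a coproduct on its cobar construction \cite{Ba, Ka}, but outside the simply connected case these formulas are infinite sums. A basis element of $\E$ is a sequence of total orders on a finite set, and we define its \emph{height} to be the largest size of a subset on which all these orders agree. An $\E$-coalgebra has \emph{finite height} if each of its elements is annihilated by all operations of sufficiently large height. For the operations of degree $0$, this is the usual conilpotence condition of Koszul duality. The reduced chains $\N(X)$ of a reduced simplicial set $X$ always have finite height.

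\subsection{Summary of results}
Let $\fh$ be the category of $\E$-coalgebras of finite height over a field $\F$. Let $\cC$ be the $\infty$-category of $E_\infty$-coalgebras in the derived $\infty$-category of $\F$. Its monoid objects are the homotopy coherent cocommutative bialgebras. Our first result is a Koszul duality theorem.

\begin{customthm}{1}[see Theorems \ref{model} and \ref{duality}]\label{thm1}
Let $\F$ be any field. The category $\fh$ has a combinatorial model structure whose cofibrations are the injective maps and whose weak equivalences are the cobar equivalences. If $\K$ denotes its underlying $\infty$-category, then the cobar construction lifts to an equivalence
\[ \HH\colon \K \xrightarrow{\ \simeq\ } \Mon(\cC). \]
\end{customthm}

For a pointed connected space $Y$, let $Y\to Y_{\F/\pi_1}$ denote its localization with respect to the $\pi_1$-$\F$-equivalences, as in \cite{RR}. This map preserves the fundamental group and rationalizes or $p$-completes the universal cover.

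\begin{customthm}{2}[see Theorem \ref{embedding}]\label{thm2}
Let $\F$ be $\Q$ or a separably closed field of characteristic $p>0$. For all reduced Kan complexes $X$ and $Y$, there is a natural equivalence
\[ \Map_{\K}(\N(X),\N(Y))\simeq \Map_*(X,Y_{\F/\pi_1}). \]
The functor $\N$ embeds the homotopy theory of pointed connected spaces up to $\pi_1$-$\F$-equivalence fully faithfully in $\K$.
\end{customthm}

In characteristic $p$, the homology of an $E_\infty$-coalgebra carries a Frobenius operation, dual to the Steenrod operation $P^0$. Following \cite{BB}, a homology group is called \emph{solvable} if it is spanned by the fixed vectors of this operation.

\begin{customthm}{3}[see Theorem \ref{image}]\label{thm3}
Let $\F$ be as in Theorem \ref{thm2}. A coalgebra $C\in\fh$ is weakly equivalent to the chains on a reduced Kan complex if and only if
\begin{enumerate}
\item the homology of its cobar construction $\Cob C$ vanishes in negative degrees,
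\item the bialgebra $H_0(\Cob C)$ is a group algebra, and
\item in characteristic $p$, all the groups $H_i(\Cob C)$ are solvable.
\end{enumerate}
\end{customthm}

Thus pointed connected spaces up to $\pi_1$-$\F$-equivalence have the same homotopy theory as the $\E$-coalgebras of finite height satisfying (1)--(3). All our results are over fields. We do not treat the question about integral chains posed in \cite[Question 2.8]{RZ}.

\smallskip

The main work lies in Theorem \ref{thm1}. Once it is known, Theorems \ref{thm2} and \ref{thm3} become questions about loop spaces, to which the results of \cite{BB} can be applied. The operad $\E$ is not cofibrant, and we have no formula for cofree coalgebras of finite height. We avoid computing any fibrant replacement by proving instead that the cobar construction, regarded as a functor to $E_\infty$-coalgebras, has a \emph{left} adjoint, given by suspension. The construction of this adjunction depends on the following property of $\E$.

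\begin{customthm}{4}[see Theorem \ref{free} and Corollary \ref{lifting}]\label{thm4}
The graded operad underlying $\E$ is the coproduct of the associative operad $\As$ and a free operad. The inclusion $\As\to\E$ is a cofibration of dg operads.
\end{customthm}

There is much earlier work on the structure carried by bar and cobar constructions. Baues \cite{Ba} and Kadeishvili \cite{Ka} constructed the bialgebra structure and its cup-$i$ refinements, and Smith \cite{Sm} and Fresse \cite{Fr1, Fr2} constructed $E_\infty$-structures. Medina-Mardones and Rivera \cite{MR} made the cobar construction of the chains on a space into a monoid in $E_\infty$-coalgebras. Young \cite{Yo} studied a bar--cobar duality between Hopf algebras and $E_2$-algebras. Our construction of the functor $\HH$ follows Fresse's method of lifting universal operations from the commutative case, with contractible cells of $\E$ as carriers. What Theorem \ref{thm1} adds is that, on coalgebras of finite height, this functor is an equivalence.

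\subsection{Organization of the paper}
Section \ref{sec_prelim} fixes conventions and states the rectification theorem of \cite{PRY}. Section \ref{sec_BE} proves Theorem \ref{thm4}. Section \ref{sec_ops} sets up the complexes of universal operations to which Theorem \ref{thm4} is applied. Theorem \ref{thm1} is proved in Section \ref{sec_duality}, and Theorems \ref{thm2} and \ref{thm3} in Section \ref{sec_spaces}.

\section{Preliminaries}\label{sec_prelim}

We work over a field $\F$, with $\Z$-graded chain complexes. Unless stated otherwise, operads have no operations of arity $0$ and dg coalgebras have no counit; adjoining a counit identifies them with coaugmented coalgebras. A coalgebra over a dg operad $\PP$ is a complex $C$ with an operad map $\PP\to\coEnd(C)$, where $\coEnd(C)(I)=\Hom(C,C^{\otimes I})$.

\subsection{The cobar construction}\label{cobar}
For a conilpotent coassociative dg coalgebra $C$, let $\Cob C=T(s^{-1}C)$ be its cobar construction, with the signs of \cite[Section 2.6]{RR}, and let $\rCob C=\Cob C/\F$. For an augmented dg algebra $R$, let $\Br R=\bigoplus_{n\geq1}(s\overline R)^{\otimes n}$ be its bar construction. We identify $\F\oplus\Br R$ with the normalized total complex of the simplicial object $[n]\mapsto R^{\otimes n}$.

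A map $f$ of conilpotent coalgebras is a \emph{cobar equivalence} if $\Cob f$ is a quasi-isomorphism. We use the following standard facts \cite{LH, Po}. The functor $\Cob$ preserves colimits and sends injective maps to cofibrations of dg algebras. Filtered quasi-isomorphisms are cobar equivalences. The unit $\rho\colon C\to\Br\Cob C$ is a cobar equivalence, and the counit $\Cob\Br R\to R$ is a quasi-isomorphism.

For a reduced simplicial set $X\in\sSet_0$, let $\N(X)=N_*(X)/N_*(\ast)$ be its reduced normalized chains, and let $\tau(X)$ be its homotopy category, which is a monoid. By \cite[Proposition 2.8.1]{RR}, there is a natural isomorphism of augmented algebras
\begin{equation}\label{H0}
\F[\tau(X)]\cong H_0(\Cob\N(X)),\qquad e\mapsto 1+s^{-1}e\quad(e\in X_1).
\end{equation}
The functor $\N$ sends categorical equivalences to cobar equivalences. A map of reduced Kan complexes is a $\pi_1$-$\F$-equivalence if and only if it induces an $\F$-homology isomorphism of loop spaces, if and only if $\N$ sends it to a cobar equivalence \cite[Section 5]{RR}.

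\subsection{The Barratt--Eccles operad}
For a non-empty finite set $I$, consider the contractible simplicial set whose $d$-simplices are the sequences $x=(\sigma_0,\dots,\sigma_d)$ of total orders on $I$. The complex $\E(I)$ is its normalized chain complex. By a \emph{simplex} of $\E(I)$ we mean a non-degenerate one. Operadic composition is the shuffle map followed by substitution of orders. The degree $0$ part of $\E$ is $\As$, there is an augmentation $\E\to\Com$, and the Alexander--Whitney map defines a diagonal $\E\to\E\otimes\E$ \cite{BF}.

\begin{definition}
For a simplex $x=(\sigma_0,\dots,\sigma_d)$, let $P_x$ be the partial order in which $a<b$ if $a$ precedes $b$ in every $\sigma_i$. The \emph{height} of $x$ is the largest cardinality of a chain in $P_x$.
\end{definition}

Given partial orders $P$ and $P'$, we write $P\circ_aP'$ for the result of substituting $P'$ for the element $a$ of $P$. Every simplex $z$ which occurs in a composite $x\circ_ay$ satisfies
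\begin{equation}\label{grading}
P_z=P_x\circ_aP_y.
\end{equation}

Let $Z$ be a simplicial object in counital cocommutative dg coalgebras, for instance the linearization of a simplicial set. The formulas of \cite{BF} make its normalized total complex an $\E$-coalgebra extending the Alexander--Whitney coproduct. A simplex $x\in\E(I)$ acts on $Z_n$ by the coproduct $Z_n\to Z_n^{\otimes I}$, followed by a signed sum of operators $\bigotimes_{a\in I}\alpha_a^*$. Here the $\alpha_a\subseteq\{0,\dots,n\}$ are faces whose dimensions add up to $n+\dim x$. The sum depends only on $x$ and $n$.

\begin{lemma}\label{faces}
If $a<b$ in $P_x$, then $\max\alpha_a\leq\min\alpha_b$ in every term of this sum.
\end{lemma}
\begin{proof}
The action is table reduction followed by interval cuts \cite{BF}. Table reduction sends $x$ to a sum of words in $I$, each written in $d+1$ rows. Row $i$ is an initial segment of $\sigma_i$, after omitting the letters which occurred in an earlier row in a position other than the last. Whenever $b$ is written, the letter $a$ has either been omitted or been written earlier in the same row. In both cases $a$ never occurs again. So every occurrence of $a$ precedes every occurrence of $b$, and the intervals assigned to $a$ precede those assigned to $b$.
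\end{proof}

\subsection{Coalgebras of finite height}

\begin{definition}
An $\E$-coalgebra $C$ has \emph{finite height} if for every $c\in C$ there is an integer $h$ such that $x(c)=0$ for all simplices $x$ of height greater than $h$. We denote by $\fh$ the category of these coalgebras, with the maps that strictly preserve all operations.
\end{definition}

A vertex of $\E(I)$ has height $|I|$. Hence the coassociative coalgebra underlying an object of $\fh$ is conilpotent, and it makes sense to speak of cobar equivalences in $\fh$.

\begin{example}
For $X\in\sSet_0$, the coalgebra $\N(X)$ has finite height. Indeed, only faces of positive dimension survive in $\N(X)$, so by Lemma \ref{faces} an operation of height greater than $n$ vanishes in degree $n$. The same holds for the reduced normalized chains of the connected simplicial cocommutative coalgebras studied in \cite{RR}.
\end{example}

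\subsection{Homotopy coherent coalgebras}\label{coherent}
Let $\D$ be the derived $\infty$-category of $\F$ and let $\cC=\mathrm{CAlg}(\D^{op})^{op}$. Its objects are counital. This $\infty$-category is presentable, its finite products are tensor products, and the forgetful functor to $\D$ is conservative and preserves colimits \cite[Section 2]{BB}. Taking the cofiber of the coaugmentation identifies the $\infty$-category $(\cC)_*$ of pointed objects with that of non-counital $E_\infty$-coalgebras \cite[Proposition 5.4.4.10]{HA}.

The localization functor from complexes to $\D$ preserves tensor products and internal homs. Therefore a coalgebra over a dg operad $\PP$, possibly colored and with nullary operations, determines a coalgebra in $\D$ over the corresponding enriched $\infty$-operad \cite{CH, PRY}. In particular, if $\PP$ is equipped with a quasi-isomorphism to the linearization of an operad in sets $\mathsf O$, then a $\PP$-coalgebra determines an $\mathsf O$-algebra in $\D^{op}$. This construction is natural in the coalgebra and in the operads.

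We fix a non-negatively graded cofibrant dg operad $\QQ$ with a surjective quasi-isomorphism $\QQ\to\Com$.

\begin{theorem}\cite[Theorems B and C]{PRY}\label{rect}
The functor just described induces an equivalence from the localization of the category of $\QQ$-coalgebras at the quasi-isomorphisms to $(\cC)_*$.
\end{theorem}

\section{A lifting property of the Barratt--Eccles operad}\label{sec_BE}

In this section we prove Theorem \ref{thm4} by a leading term argument, of the kind used by Radford \cite{Ra} for shuffle algebras.

\subsection{Least shuffles}
Let $E(n)$ be the set of simplices $x=(\sigma_0,\dots,\sigma_d)$ on $\{1,\dots,n\}$ for which $\sigma_0$ is the standard order. The spans of these sets form a non-symmetric graded operad, whose symmetrization is the graded operad underlying $\E$.

We call the passage from $\sigma_{i-1}$ to $\sigma_i$ a \emph{step} of $x$. Its \emph{color} is the lexicographically least pair $(a,b)$, with $a<b$, whose relative order it changes. Cut the sequence of steps immediately before each step whose color is strictly larger than all earlier colors. The resulting segments are the \emph{runs} of $x$.

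Let $t$ be a planar rooted tree whose vertices are labeled by elements of $E$. Its composite in $\E$ is the signed sum of the simplices obtained by performing the steps of all the labels in some interleaved order. Suppose that a step of the label of a vertex $v$ has color $(a,b)$. Then in the composite it has color $(a',b')$, where $a'$ and $b'$ are the first leaves above the inputs $a$ and $b$ of $v$. This relabeling preserves the order of colors, and steps of different vertices receive different colors. So the terms of the composite have pairwise different color sequences. Let $\langle t\rangle$ be the term whose color sequence is lexicographically least.

This term is found by always performing the available step of least color. Once the first step of a run is performed, the remaining steps of that run have no larger color, so they are performed next. Consequently:
\begin{itemize}
\item[$(*)$] The simplex $\langle t\rangle$ is obtained by sorting the runs of all the labels by their first colors, and its runs are exactly these runs.
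\end{itemize}
Sorting can be done in stages, so $t\mapsto\langle t\rangle$ makes $E$ a non-symmetric operad in sets. Its elements of dimension $0$ form the associative operad.

\subsection{Unique factorization}
A non-empty subset $J\subseteq\{1,\dots,n\}$ is a \emph{block} of $x\in E(n)$ if it is an interval for every $\sigma_i$ and every run of $x$ is of one of two kinds:
\begin{itemize}
\item \emph{inside} $J$: each of its steps changes only the order within $J$;
\item \emph{outside} $J$: none of its steps changes the order within $J$.
\end{itemize}
A block is \emph{proper} if $1<|J|<n$.

If $x=\langle t\rangle$, then by $(*)$ the leaves above any edge of $t$ form a block. Conversely, a family of blocks of $x$, any two of which are nested or disjoint, determines a planar tree. Every run of $x$ then changes the order of the inputs at exactly one vertex. Label each vertex by the sequence of orders induced on its inputs, omitting repetitions. The runs of this label are the runs of $x$ which belong to the vertex. So we obtain a labeled tree $t$ with $\langle t\rangle=x$, and it is the only one of this shape.

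Let $W$ be the set of elements of $E$ of positive dimension which have no proper block.

\begin{theorem}\label{free}
The graded operad underlying $\E$ is the coproduct of $\As$ and the free operad on the free $\Sigma$-set generated by $W$.
\end{theorem}
\begin{proof}
Let $E'$ be the coproduct, in non-symmetric operads in sets, of the associative operad and the free operad on $W$. We show by induction on $n$ that $E'(n)\to E(n)$ is bijective.

If $x\in E(n)$ has no proper block, then it is the identity, the binary product, or an element of $W$, and it has exactly one preimage. Otherwise, each proper block $J$ expresses $x$ as a composite of two elements of smaller arity. By induction, $J$ determines a preimage $t_J$ of $x$. Every preimage arises in this way, so it remains to show that $t_J=t_K$ for any two proper blocks $J$ and $K$.

If $J$ and $K$ are nested or disjoint, both $t_J$ and $t_K$ come from the tree determined by $\{J,K\}$. Otherwise, we may assume that the non-empty sets $A=J\setminus K$, $B=J\cap K$ and $C=K\setminus J$ occur in this order in $\sigma_0$. Since $J$ and $K$ are intervals for each $\sigma_i$, the sets $A,B,C$ are adjacent intervals for $\sigma_i$, in the order $ABC$ or $CBA$. A step passing from one of these orders to the other would change both the order within $J$ and the position of $C$ relative to $J$. This is impossible, so the order is always $ABC$.

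A run may be inside $J$ and outside $K$, inside both, outside $J$ and inside $K$, or outside both. In these four cases it changes, respectively, only the order within $A$, only the order within $B$, only the order within $C$, or nothing within $J\cup K$. Thus $A$, $B$, $C$ and $J\cup K$ are blocks, and in the corresponding tree the vertex with inputs $A,B,C$ is labeled by the ternary product. The elements $t_J$ and $t_K$ come from the two bracketings of this product, so they are equal in $E'$.

Finally, composition in $\E$ defines a linear map $\F E'(n)\to\F E(n)$ which sends $t$ to $\pm\langle t\rangle$ plus simplices with larger color sequences. In each degree these spaces are finite-dimensional and the map is triangular, so it is an isomorphism.
\end{proof}

\subsection{Lifting with carriers}
A \emph{poset-filtered operad} is a dg operad $\OO$ with a subcomplex $\OO_P\subseteq\OO(I)$ for each partial order $P$ on $I$. We require these subcomplexes to be natural for bijections and to satisfy
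\[ \OO_{P'}\subseteq\OO_P\ \text{ if }P\subseteq P',\qquad \OO_P\circ_a\OO_{P'}\subseteq\OO_{P\circ_aP'}, \]
as well as $\OO_P=\OO(I)$ for the discrete order $P$. Maps are required to preserve the subcomplexes. By \eqref{grading}, the operads $\As\subseteq\E$ are poset-filtered, with $\E_P$ spanned by the simplices $x$ such that $P\subseteq P_x$. The complex $\E_P$ is the normalized chain complex of the contractible simplicial set whose vertices are the linear extensions of $P$. So its augmentation $\E_P\to\F$ is a surjective quasi-isomorphism.

\begin{corollary}\label{lifting}
Let $\pi\colon\OO\to\OO'$ be a map of poset-filtered operads such that every $\OO_P\to\OO'_P$ is a surjective quasi-isomorphism. Then $\As\to\E$ has the left lifting property with respect to $\pi$ in poset-filtered operads. In particular, taking constant filtrations, $\As\to\E$ is a cofibration of dg operads.
\end{corollary}
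\begin{proof}
Let $\psi\colon\E\to\OO'$ be given, together with a lift on $\As$. By Theorem \ref{free}, it suffices to define the lift $\ell$ on $W$, and we do so by induction on dimension, with $\ell(w)\in\OO_{P_w}$. Suppose that this has been done below dimension $d$. Then $\ell$ is defined, and commutes with differentials, in degrees less than $d$. By \eqref{grading}, a simplex $x$ is a linear combination of composites of generators whose partial orders compose to $P_x$. So $\ell$ preserves the filtrations in these degrees.

For $w\in W$ of dimension $d$, it follows that $\ell(\partial w)$ is a cycle in $\OO_{P_w}$ lying over $\partial\psi(w)$. Since $\OO_{P_w}\to\OO'_{P_w}$ is surjective with acyclic kernel, we can choose $\ell(w)\in\OO_{P_w}$ over $\psi(w)$ with boundary $\ell(\partial w)$.
\end{proof}

\section{Universal operations}\label{sec_ops}

In this section $\PP$ denotes either $\E$ or $\Com$, and we put $\Com_P=\F$ for every partial order $P$.

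\subsection{Word complexes}
For finite sets $K$ and $L$, the universal operations $C^{\otimes K}\to C^{\otimes L}$ on $\PP$-coalgebras form the complex
\[ \PP(K,L)=\bigoplus_{f\colon L\twoheadrightarrow K}\ \bigotimes_{k\in K}\PP(f^{-1}(k)). \]
These are the morphism complexes of a symmetric monoidal dg category. If $K$ and $L$ are totally ordered, each order-preserving surjection $f$ determines a tensor product of iterated coproducts. We call linear combinations of such operations \emph{planar}.

\begin{definition}
A \emph{word complex} $F$ consists of finite-dimensional graded vector spaces $F_n$, $n\geq0$, and a matrix $\delta$ of degree $-1$ and square zero whose $(n,m)$-entry is a planar operation $C^{\otimes n}\to C^{\otimes m}$ with coefficients in $\Hom(F_n,F_m)$. Its value on a conilpotent coalgebra $C$ is the complex
\[ F(C)=\bigoplus_{n\geq0}F_n\otimes C^{\otimes n}, \]
whose differential is the sum of $\delta$ and the internal differential of $C$.
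\end{definition}

The entries of a product of such matrices are finite sums, because $\PP(K,L)=0$ for $|K|>|L|$. The functors $C$, $\rCob C$, $(\Cob C)^{\otimes q}$ and $\Br\Cob C$ are word complexes, where the letters from $C$ are read from left to right.

\subsection{Admissible operations}
Let $F$ and $G^i$, for $i$ in a finite set $I$, be word complexes, and let $P$ be a partial order on $I$. For a family of lengths $m=(m_i)_{i\in I}$, consider the set of output letters
\[ L_m=\{(i,j): i\in I,\ 1\leq j\leq m_i\}. \]
We order it partially by declaring $(i,j)<(i',j')$ if $i<i'$ in $P$, or if $i=i'$ and $j<j'$.

\begin{definition}
The \emph{$P$-admissible operations} $F\to\bigotimes_iG^i$ are the elements of the graded vector space
\[ \Op^P_{\PP}(F;(G^i))=\prod_{n,m}\ \bigoplus_f\ \Hom\Big(F_n,\bigotimes_iG^i_{m_i}\Big)\otimes\bigotimes_{k=1}^n\PP_{f^{-1}(k)}. \]
Here $f$ runs over the order-preserving surjections $L_m\to\{1,\dots,n\}$, and each fiber $f^{-1}(k)$ carries the induced partial order. We omit $P$ when it is discrete.
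\end{definition}

\begin{proposition}\label{ops}
\begin{enumerate}
\item The composite at $a\in I$ of a $P$-admissible operation and a $P'$-admissible operation is $(P\circ_aP')$-admissible. The $P$-admissible operations form a complex, whose differential is that of $\PP$ plus the commutator with $\delta$.
\item The map $\Op^P_{\E}(F;(G^i))\to\Op^P_{\Com}(F;(G^i))$ is surjective with acyclic kernel.
\item Admissible operations over $\E$ define maps $F(C)\to\bigotimes_iG^i(C)$, naturally in $C\in\fh$ and compatibly with differentials and composition.
\item For every $z\in F(C)$, with $C\in\fh$, there is an integer $h'$ with the following property. If $G^i_0=0$ for all $i$ and $P$ has a chain with more than $h'$ elements, then all $P$-admissible operations annihilate $z$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) A term of the composite is indexed by a composite $fg$ of order-preserving surjections. Let $l<l'$ lie in the same fiber of $fg$. If $g(l)<g(l')$, then the first operation places $l$ before $l'$ at every vertex. If $g(l)=g(l')$, then the second one does. This proves the first claim. The second follows because the matrices $\delta$ are admissible.

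(2) Surjectivity is clear. Filter the kernel by $|L_m|-n\geq0$, a quantity which the differential does not decrease. This decreasing filtration is complete. On the associated graded, only the length-preserving parts of the matrices $\delta$ remain. Each graded piece is therefore a product of finite sums of complexes of the form
\[ \Hom\Big(F_n,\bigotimes_iG^i_{m_i}\Big)\otimes\ker\Big(\bigotimes_k\E_{f^{-1}(k)}\to\F\Big), \]
and these are acyclic. Hence the kernel is acyclic.

(3) and (4) We may assume that $z=\phi\otimes c_1\otimes\dots\otimes c_n$. Choose $h$ so that all simplices of height greater than $h$ annihilate every $c_k$. A term indexed by $f$ vanishes on $z$ if some fiber of $f$ contains a chain with more than $h$ elements. So it vanishes if $L_m$ contains a chain with more than $h'=nh$ elements. In particular, only the finitely many $m$ with all $m_i\leq h'$ contribute, which gives (3). If all $m_i\geq1$, every chain in $P$ lifts to $L_m$, which gives (4).
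\end{proof}

An operation over $\Com$ is determined by its values on conilpotent cocommutative coalgebras. To see this, evaluate it on the coalgebra spanned by the non-empty finite subsets of $\mathbb N$, whose coproduct is the sum over all decompositions into two disjoint non-empty subsets. Identities between operations over $\Com$ may therefore be checked on actual coalgebras.

\section{The homotopy theory of coalgebras of finite height}\label{sec_duality}

\subsection{The model structure}
We use the method of \cite[Sections 6.1--6.2]{RR}, in the following form. Let $\Phi$ be a colimit-preserving functor from a locally $\aleph_1$-presentable category to an $\aleph_1$-combinatorial model category. Let $\mathcal I$ be a set of maps between $\aleph_1$-presentable objects which $\Phi$ sends to cofibrations. Suppose that every map between $\aleph_1$-presentable objects factors as an $\mathcal I$-cofibration followed by a map which $\Phi$ sends to a trivial fibration. Then there is a combinatorial model structure with generating cofibrations $\mathcal I$ and weak equivalences detected by $\Phi$.

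\begin{theorem}\label{model}
There is a combinatorial model structure on $\fh$ with the injective maps as cofibrations and the cobar equivalences as weak equivalences. The functor $\Cob$ to dg algebras is left Quillen, and so is $\N\colon\sSet_0\to\fh$ for the Joyal model structure on $\sSet_0$.
\end{theorem}
\begin{proof}
Finite height is inherited by sums, quotients and subcoalgebras, so colimits in $\fh$ are computed in complexes. Since $\E$ has a countable basis, each element of a coalgebra lies in a subcoalgebra of countable dimension. Thus $\fh$ is locally $\aleph_1$-presentable, and its $\aleph_1$-presentable objects are those of countable dimension. Let $\mathcal I$ consist of the injective maps between them. Any inclusion $C\subseteq D$ is a transfinite composite of inclusions $C'\subseteq C'+D'$ with $D'$ of countable dimension, and such an inclusion is a pushout of $C'\cap D'\subseteq D'$. So the $\mathcal I$-cofibrations are exactly the injective maps.

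The diagonal of $\E$ makes $C\otimes N_*(\Delta^1)$ an $\E$-coalgebra. It has finite height, because passing to a face of a simplex does not lower the height. The two inclusions of $C$ into it are filtered quasi-isomorphisms for the filtrations induced by the coradical filtration of $C$. So $\Cob$ sends them to trivial cofibrations. Hence any $C\to C'$ factors through its mapping cylinder as an injective map followed by a map $r$ such that $\Cob r$ is a retraction of a trivial cofibration. In particular, $\Cob r$ is a trivial fibration. This gives the model structure. The remaining claims follow from Subsection \ref{cobar}.
\end{proof}

We write $\K$ for the underlying $\infty$-category. It is presentable, and $C\mapsto\Cob C$ is a conservative functor $\K\to\D$ which preserves sifted colimits.

\subsection{The cobar bialgebra}
If $C$ is conilpotent and cocommutative, then $\Cob C$ is a cocommutative dg bialgebra in which the generators $s^{-1}c$ are primitive. So $[q]\mapsto(\Cob C)^{\otimes q}$ is a simplicial object in counital cocommutative dg coalgebras.

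Let $\Delta^{\sqcup}$ be the colored operad in sets whose colors are the ordinals $[q]$ and whose operations are the finite, possibly empty, families of order-preserving maps $([q_i]\to[q])_{i\in I}$. Such a family determines a natural map
\[ (\Cob C)^{\otimes q}\to\bigotimes_{i\in I}(\Cob C)^{\otimes q_i}, \]
namely the iterated coproduct followed by simplicial operators. This map distributes the input letters among the outputs and keeps their order within each output. So it is admissible, and we obtain a map of colored dg operads $\F\Delta^{\sqcup}\to\Op_{\Com}$. Define
\[ \TT=\F\Delta^{\sqcup}\times_{\Op_{\Com}}\Op_{\E}. \]
By Proposition \ref{ops}, the projection $\TT\to\F\Delta^{\sqcup}$ is a surjective quasi-isomorphism, and the complexes $(\Cob C)^{\otimes q}$ form a $\TT$-coalgebra for every $C\in\fh$. By Subsection \ref{coherent}, they determine a $\Delta^{\sqcup}$-algebra in $\D^{op}$. By \cite[Theorem 2.4.3.18]{HA}, this is the same as a simplicial object of $\cC$, which we denote by $\HH(C)$.

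\begin{proposition}\label{bialgebra}
\begin{enumerate}
\item This construction defines a functor $\HH\colon\K\to\Mon(\cC)$. The homology of $\HH(C)$, with its product, unit and counit, is the augmented algebra $H_*(\Cob C)$.
\item For $X\in\sSet_0$, the isomorphism \eqref{H0} identifies $H_0(\HH\N(X))$ with the monoid bialgebra $\F[\tau(X)]$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Consider the identity map of $(\Cob C)^{\otimes q}$, regarded as an operation with $q$ outputs of color $[1]$. It is a cycle in $\Op_{\E}$, and it lies over the operation associated with the family of edges $\{i-1,i\}\subseteq[q]$. So it represents the $q$-th Segal map of $\HH(C)$, which is therefore an equivalence. In the same way, the product, unit and augmentation of $\Cob C$ are cycles representing the corresponding structure maps. Cobar equivalences are clearly sent to equivalences.

(2) For the nerve of the group $\Z$, the coproduct is an algebra map $\F[t^{\pm1}]\to\F[t_1^{\pm1},t_2^{\pm1}]$. It sends $t$ to a unit, hence to a scalar multiple of a monomial, and the counit axioms force this to be $t_1t_2$. The map from $S^1=\Delta^1/\partial\Delta^1$ to this nerve induces the inclusion $\F[t]\subseteq\F[t^{\pm1}]$, so $t$ has coproduct $t\otimes t$ for $S^1$ as well. By naturality, the same holds for every edge of every $X$.
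\end{proof}

For non-empty $I$, the operations of $\TT$ lying over the multiples of $(\id_{[1]})_{i\in I}$ form a dg operad with a surjective quasi-isomorphism to $\Com$. We fix a lift of $\QQ\to\Com$ to this operad. Then $\Cob C$ is naturally a $\QQ$-coalgebra, and so is its quotient $\rCob C$ by $\Cob0=\F$. By construction, the resulting functor
\[ \rCob\colon\K\to(\cC)_* \]
sends $C$ to the pointed coalgebra underlying the monoid $\HH(C)$. Our goal is to construct a left adjoint to this functor.

\subsection{The suspension and the unit}
Write $\N(S^1)=\F s$, with $s$ of degree $1$. Its coalgebra structure is a map $\kappa\colon\E\to\coEnd(\F s)$ which vanishes on all simplices of height at least $2$. Apply Corollary \ref{lifting} to the map $\coEnd(\F s)\otimes\QQ\to\coEnd(\F s)$, where both operads are filtered by zero at every non-discrete partial order. We obtain a lift of $\kappa$,
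\[ \lambda\colon\E\to\coEnd(\F s)\otimes\QQ, \]
which also vanishes on all simplices of height at least $2$.

\begin{definition}
The \emph{suspension} $\Sigma A$ of a $\QQ$-coalgebra $A$ is the complex $\F s\otimes A$, with $\E$ acting through $\lambda$.
\end{definition}

The coalgebra $\Sigma A$ has finite height and its coproduct is zero, so $\Cob\Sigma A$ is the tensor algebra $T(A)$. Hence $\Sigma$ sends quasi-isomorphisms to cobar equivalences. By Theorem \ref{rect}, it induces a functor $\Sigma\colon(\cC)_*\to\K$.

\begin{proposition}\label{unit}
There is an operad map $\theta\colon\QQ\to\QQ$ over $\Com$ such that the inclusion of the generators is a natural map of $\QQ$-coalgebras $\theta^*A\to\rCob\Sigma A$.
\end{proposition}
\begin{proof}
Let $\mathcal U\subseteq\E$ be the dg ideal spanned by the simplices of height at least $2$. Consider an admissible operation $\rCob\to\rCob^{\otimes I}$. Its components with $n=1$ and some $m_i\geq2$ have coefficients in $\mathcal U$, so they vanish on $\Sigma A$. Thus $A\subseteq\rCob\Sigma A$ is a subcoalgebra, on which the operation acts by its component with $n=1$ and all $m_i=1$.

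Taking this component modulo $\mathcal U$ is a map of dg operads to $\coEnd(\F s^{-1})\otimes\E/\mathcal U$. Indeed, in the same component of a composite or of a differential, all other terms pass through a word of length at least $2$, and so have coefficients in $\mathcal U$. Let $\theta$ be the composite
\[ \QQ\to\coEnd(\F s^{-1})\otimes\E/\mathcal U\xrightarrow{\ \id\otimes\lambda\ }\coEnd(\F s^{-1}\otimes\F s)\otimes\QQ=\QQ. \]
Then the subcoalgebra $A$ is $\theta^*A$.

The composite of $\theta$ with the augmentation factors through $H_0(\QQ)=\Com$. So it is determined by the scalar by which it multiplies the binary generator. To compute this scalar, take $A=\F$ with $\QQ$ acting through $\Com$, so that $\Sigma A=\N(S^1)$. By Proposition \ref{bialgebra}(2), the generator $y=t-1$ has reduced coproduct $y\otimes y$. Hence the scalar is $1$.
\end{proof}

Since $\theta$ is a map over $\Com$, the functor $\theta^*$ induces the identity of $(\cC)_*$. So Proposition \ref{unit} gives a natural transformation $\eta\colon\id\to\rCob\Sigma$.

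\subsection{The counit}
For a conilpotent coassociative coalgebra $C$, let
\[ M(C)=\big(C\otimes N_*(\Delta^1)\big)\oplus_{C\otimes\{1\}}\Br\Cob C \]
be the mapping cylinder of $\rho$. The projection $M(C)\to\Br\Cob C$ and the inclusion of $C=C\otimes\{0\}$ into $M(C)$ are cobar equivalences of coassociative coalgebras. The bar words of length one form a subcoalgebra $s\rCob C$ with zero coproduct.

\begin{proposition}\label{counit}
For $C\in\fh$, the coproduct of $M(C)$ extends naturally to an $\E$-coalgebra structure of finite height, for which the inclusions
\[ \Sigma\rCob C\longrightarrow M(C)\longleftarrow C \]
are maps of $\E$-coalgebras.
\end{proposition}
\begin{proof}
The functor $M$ is a word complex with $M_0=0$, and $U(C)=C\oplus s\rCob C$ is a word subcomplex. We first construct the required structure over $\Com$ and then lift it.

\smallskip

\emph{Step 1.} Let $C$ be conilpotent and cocommutative. Then $\Br\Cob C$ is the reduced normalized complex of a simplicial cocommutative dg coalgebra, so it is an $\E$-coalgebra. The subcomplex $s\rCob C$ is a subcoalgebra, on which $x\in\E(I)$ acts by $\kappa(x)$ tensored with the $I$-fold reduced coproduct of $\Cob C$.

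We claim that $\rho$ is a map of $\E$-coalgebras, where $\E$ acts on $C$ through $\Com$. This is clear for operations of degree $0$. The element $\rho(c)$ is a sum of bar words all of whose entries are primitive. Apply a simplex of dimension $d>0$ to such a word of length $n$. Each term of the result has $n+d$ bar entries in total, while each of the $n$ primitive elements contributes to only one entry. So some entry equals $1$, and the term is degenerate. This proves the claim.

The complex $C\otimes N_*(\Delta^1)$ is a coalgebra over $\Com\otimes\E=\E$. Hence the pushout $M(C)$ is an $\E$-coalgebra, and $U(C)$ is a subcoalgebra. A simplex $x$ acts on $M$ by a $P_x$-admissible operation over $\Com$. On $C\otimes N_*(\Delta^1)$ this is automatic, since there is only one input letter. On $\Br\Cob C$ it follows from Lemma \ref{faces}: the letters keep their order within each output, and if $a<b$ in $P_x$, then all letters of the output $a$ precede all letters of the output $b$.

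\smallskip

\emph{Step 2.} Let $\OO_P$ be the complex of $P$-admissible operations $M\to M^{\otimes I}$ over $\E$ which send $U$ to $U^{\otimes I}$. Let $\OO'_P$ be the complex of pairs consisting of such an operation over $\Com$ and a $P$-admissible operation $U\to U^{\otimes I}$ over $\E$, which agree on $U$ over $\Com$. By Proposition \ref{ops}(1), these define poset-filtered operads. The evident map $\OO_P\to\OO'_P$ is surjective, as one sees component by component. Its kernel is the kernel of
\[ \Op^P_{\E}(M/U;(M)_{i\in I})\to\Op^P_{\Com}(M/U;(M)_{i\in I}), \]
which is acyclic by Proposition \ref{ops}(2).

The $\E$-coalgebra structure of $C\oplus\Sigma\rCob C$ is given by universal operations on $U$, and a simplex $x$ acts by a $P_x$-admissible one. On $C$ this is a tautology. On $\Sigma\rCob C$ it holds because $\QQ$ acts admissibly on $\rCob$ and $\lambda(x)=0$ unless $P_x$ is discrete. Since $\lambda$ lifts $\kappa$, this structure agrees over $\Com$ with that of Step 1. Together they define a map of poset-filtered operads $\E\to\OO'$.

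The coproduct of $M$ is planar, so it lifts this map on $\As$. By Corollary \ref{lifting}, the lift extends to a map of poset-filtered operads $\E\to\OO$. By Proposition \ref{ops}(3), this makes $M(C)$ naturally an $\E$-coalgebra containing $C\oplus\Sigma\rCob C$, for every $C\in\fh$. It has finite height by Proposition \ref{ops}(4).
\end{proof}

Inverting the cobar equivalence $C\to M(C)$, we obtain a natural transformation $\varepsilon\colon\Sigma\rCob\to\id$ of endofunctors of $\K$.

\subsection{The equivalence}

\begin{proposition}\label{adjunction}
The transformation $\eta$ exhibits $\Sigma\colon(\cC)_*\to\K$ as a left adjoint of $\rCob$.
\end{proposition}
\begin{proof}
We first show that $\varepsilon\Sigma\circ\Sigma\eta$ and $\rCob\varepsilon\circ\eta\rCob$ are equivalences. This can be checked on underlying coassociative coalgebras and on underlying complexes, respectively. The composite
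\[ \Sigma\theta^*A\to\Sigma\rCob\Sigma A\to M(\Sigma A)\xrightarrow{\ \sim\ }\Br\Cob\Sigma A \]
is the cobar equivalence $\rho$, because the coproduct of $\Sigma A$ is zero. The composite
\[ \theta^*\rCob C\to\rCob\Sigma\rCob C\to\rCob M(C)\xrightarrow{\ \sim\ }\rCob\Br\Cob C\xrightarrow{\ \sim\ }\rCob C \]
is the identity. This proves both claims.

Now $\eta$ and $\varepsilon$ induce maps in both directions between $\Map(\Sigma A,C)$ and $\Map(A,\rCob C)$. By naturality, one composite of these maps is precomposition with $\varepsilon\Sigma\circ\Sigma\eta$, and the other is postcomposition with $\rCob\varepsilon\circ\eta\rCob$. Both composites are equivalences, so both maps are.
\end{proof}

\begin{theorem}\label{duality}
For every field $\F$, the functor $\HH\colon\K\to\Mon(\cC)$ is an equivalence.
\end{theorem}
\begin{proof}
The functor $\HH$ commutes with $\rCob$ and the forgetful functor $\Mon(\cC)\to(\cC)_*$. Both of these functors to $(\cC)_*$ are conservative, preserve geometric realizations, and have left adjoints. By the Barr--Beck--Lurie theorem, in the form of \cite[Corollary 4.7.3.16]{HA}, it suffices to show that $\eta$ induces an equivalence from the free monoid on the pointed coalgebra $\F\oplus A$ to $\HH(\Sigma A)$.

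The forgetful functor $\cC\to\D$ is monoidal and preserves colimits. So the homology of this free monoid is the tensor algebra on $H_*(A)$. By Proposition \ref{bialgebra}(1), the homology of $\HH(\Sigma A)$ is also this tensor algebra. The induced map is an algebra map, and by Proposition \ref{unit} it restricts to an isomorphism between the spaces of generators. Hence it is an isomorphism.
\end{proof}

\section{Comparison between $\sSet_0$ and $\fh$}\label{sec_spaces}

\subsection{Coalgebraic preliminaries}
Let $\Spc$ be the $\infty$-category of spaces. The chains functor $\F[-]\colon\Spc\to\cC$ preserves colimits and finite products. Its right adjoint is the functor of points $\Pt=\Map_{\cC}(\F,-)$, and the adjunction passes to monoid objects.

An object $A$ of $\cC$ is \emph{simply connected} if it is connective, $H_0(A)=\F$ and $H_1(A)=0$. In characteristic $p$, let $\varphi$ be the Frobenius of $\F$. There is a natural operation $\mathfrak F\colon H_i(A)\to\varphi^*H_i(A)$, which is dual to the Steenrod operation $P^0$ and, like it, commutes with suspension \cite[Section 3]{BB}. We call $A$ \emph{solvable} if every $H_i(A)$ is spanned by the vectors $v$ with $\mathfrak F(v)=1\otimes v$. The chains on any space are solvable.

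\begin{theorem}\cite[Theorems 1.2 and 1.3]{BB}\label{BB}
Let $\F$ be separably closed of characteristic $p>0$. Then $\F[-]$ is fully faithful on $p$-complete nilpotent spaces, not necessarily connected. Every simply connected solvable coalgebra is equivalent to the chains on a simply connected $p$-complete space.
\end{theorem}

We also need three standard facts.

\begin{lemma}\label{standard}
\begin{enumerate}
\item Let $A\in\cC$ be connective, with $H_0(A)=\F[G]$ for a set $G$. Then $A$ is the coproduct of coalgebras $A^g$, $g\in G$, with $H_0(A^g)=\F$, and $\Pt(A)\simeq\coprod_g\Pt(A^g)$.
\item Let $\F=\Q$ and let $V\in\D$ have homology only in positive degrees. Then $\Q[\Omega^\infty V]$ is the cofree connective coalgebra on $V$.
\item Let $B$ be a simply connected coalgebra. Pullback along a point $\F\to B$ preserves connective coalgebras and their colimits. Moreover, $\F[-]$ preserves fibers of maps to simply connected spaces.
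\end{enumerate}
\end{lemma}
\begin{proof}
(1) The characteristic function of $g$ is an idempotent of the commutative algebra $A$ in $\D^{op}$. It splits off a factor $A^g$, whose points are the points of $A$ at which the idempotent takes the value $1$. The map $\bigoplus_gA^g\to A$ is an equivalence, because $H_*(A)$ is a comodule over $\F[G]$. Finally, every point of $A$ determines a set-like element of $\F[G]$, that is, an element of $G$.

(2) The limit $\prod_j(V^{\otimes j})^{h\Sigma_j}$ is preserved by tensoring with connective complexes, since the invariants are retracts and only finitely many factors contribute in each degree. So it is the cofree connective coalgebra, by \cite[Section 3.1.3]{HA} applied to the opposite category. The map to it from $\Q[\Omega^\infty V]$ is an equivalence, by the classical computation of the rational homology of Eilenberg--Mac Lane spaces.

(3) The pullback of $A\to B$ is the limit of the cosimplicial coalgebra $B^{\otimes\bullet}\otimes A$. If $A$ is connective, the normalized term in cosimplicial degree $j$ is $2j$-connective. So the totalization in $\D$ is connective and is computed, in each degree, by a finite stage of its tower. In particular, it commutes with tensor powers and with colimits in $A$. Coalgebras are the symmetric monoidal functors $\mathrm{Fin}^{op}\to\D$, and limits of lax symmetric monoidal functors are computed pointwise. It follows that this totalization underlies the limit in $\cC$. The last claim is now the Eilenberg--Moore theorem.
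\end{proof}

Let $L_{\F}$ denote Bousfield localization with respect to $\F$-homology. On a space with nilpotent components, it rationalizes or $p$-completes each component.

\begin{corollary}\label{points}
Let $\F$ be $\Q$ or separably closed of positive characteristic. If every component of a space $Z$ is equivalent to an $H$-space, then the unit $Z\to\Pt(\F[Z])$ is the localization $Z\to L_{\F}Z$. Consequently, the counit $\F[\Pt(A)]\to A$ is an equivalence for $A=\F[Z]$.
\end{corollary}
\begin{proof}
Since $\F[Z]\simeq\F[L_{\F}Z]$, it suffices to show that the unit is an equivalence when $Z$ is local. In positive characteristic this is Theorem \ref{BB}. Over $\Q$, each component of $Z$ is a product of rational Eilenberg--Mac Lane spaces, so the claim follows from Lemma \ref{standard}(1) and (2).
\end{proof}

\subsection{Full faithfulness}
The rigidification functor $\mathfrak C$ identifies the Joyal homotopy theory of $\sSet_0$ with $\Mon(\Spc)$ \cite[Section 3]{CHL}. It sends a Kan complex to its loop space.

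\begin{proposition}\label{loops}
Over any field $\F$, there is an equivalence $\HH\N(X)\simeq\F[\mathfrak CX]$ in $\Mon(\cC)$, natural in $X\in\sSet_0$.
\end{proposition}
\begin{proof}
Both sides define functors $\Mon(\Spc)\to\Mon(\cC)$ which preserve colimits; for the left side, this follows from Theorems \ref{model} and \ref{duality}. The source is freely generated under sifted colimits by the ordinary category of finitely generated free monoids, which correspond to finite wedges of copies of $S^1$. On these objects, both functors take values concentrated in degree $0$. Such values form a full subcategory of $\Mon(\cC)$ equivalent to the ordinary category of cocommutative bialgebras. The two restrictions are therefore naturally isomorphic by Proposition \ref{bialgebra}(2).
\end{proof}

The right adjoint of $\N\colon\sSet_0\to\fh$ sends $C$ to the simplicial set whose $n$-simplices are the maps of $\E$-coalgebras $\N(\Delta^n/\mathrm{sk}_0\Delta^n)\to C$.

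\begin{theorem}\label{embedding}
Let $\F$ be $\Q$ or separably closed of positive characteristic, and let $Y$ be a reduced Kan complex. Then the derived unit of this Quillen adjunction at $Y$ is the localization $Y\to Y_{\F/\pi_1}$, and
\[ \Map_{\K}(\N(X),\N(Y))\simeq\Map_*(X,Y_{\F/\pi_1}) \]
naturally in $X\in\sSet_0$. The restriction of $\N$ to Kan complexes induces a fully faithful functor to $\K$ from the localization of pointed connected spaces at the $\pi_1$-$\F$-equivalences.
\end{theorem}
\begin{proof}
By Theorem \ref{duality} and Proposition \ref{loops}, the derived adjunction is identified with
\[ \F[-]\colon\Mon(\Spc)\rightleftarrows\Mon(\cC)\colon\Pt. \]
All components of $\Omega Y$ are equivalent to the identity component. So by Corollary \ref{points}, the unit at $\Omega Y$ is a map of monoids $\Omega Y\to L_{\F}\Omega Y$. Its target is group-like, so it is obtained by looping a map $Y\to Y'$ of pointed connected spaces. This map is a $\pi_1$-$\F$-equivalence, since it is a homology isomorphism on loop spaces.

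By adjunction, $\Map_{\K}(\N(X),\N(Y))\simeq\Map_*(X,Y')$. As a functor of a Kan complex $X$, the left side inverts $\pi_1$-$\F$-equivalences. So $Y'$ is local, and $Y'\simeq Y_{\F/\pi_1}$. In particular, the unit is an equivalence at every local space, which gives the last statement.
\end{proof}

\begin{corollary}
Let $\F$ be $\Q$ or any field of positive characteristic. Two reduced Kan complexes $X$ and $Y$ are connected by a zigzag of $\pi_1$-$\F$-equivalences if and only if $\N(X)$ and $\N(Y)$ are connected by a zigzag of cobar equivalences in $\fh$.
\end{corollary}
\begin{proof}
One direction was recalled in Subsection \ref{cobar}. For the other, extension of scalars preserves finite height and cobar equivalences, and does not change the class of $\pi_1$-$\F$-equivalences. So in positive characteristic we may pass to a separable closure. Now apply Theorem \ref{embedding}.
\end{proof}

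\subsection{The essential image}

\begin{theorem}\label{image}
Let $\F$ be $\Q$ or separably closed of characteristic $p>0$. An object $C\in\K$ is equivalent to $\N(X)$ for some reduced Kan complex $X$ if and only if $\HH(C)$ is connective, the bialgebra $H_0(\Cob C)$ is a group algebra, and, in characteristic $p$, the coalgebra $\HH(C)$ is solvable.
\end{theorem}
\begin{proof}
The conditions are necessary by Proposition \ref{loops}. Conversely, suppose that they hold, and write $R=\HH(C)$ and $H_0(R)=\F[G]$.

It suffices to show that the coalgebra underlying $R$ is of the form $\F[Z]$, with $Z$ as in Corollary \ref{points}. For then the counit $\F[\Pt(R)]\to R$ is an equivalence of monoids, and $\pi_0\Pt(R)\cong G$. So $\Pt(R)\simeq\Omega X$ for a reduced Kan complex $X$, and $C\simeq\N(X)$ by Theorem \ref{duality} and Proposition \ref{loops}.

\smallskip

\emph{The rational case.} Decompose $R$ as $\coprod_gR^g$ by Lemma \ref{standard}(1). The homology $H_*(R^1)$ is a connected cocommutative Hopf algebra. By the Milnor--Moore and Poincar\'e--Birkhoff--Witt theorems \cite{MM}, it is the cofree connected cocommutative coalgebra on its space $V$ of primitives. Multiplication by $g$ shows that the same is true of $H_*(R^g)$. Choose a map $R^g\to V$ in $\D$ which induces the projection onto the cogenerators. By Lemma \ref{standard}(2), it extends to a map of coalgebras $R^g\to\Q[\Omega^\infty V]$, which is an isomorphism on homology. So we may take $Z=G\times\Omega^\infty V$.

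\smallskip

\emph{The case of characteristic $p$.} We first show that connective solvable coalgebras are closed under tensor products and geometric realizations. For a connective coalgebra $A$, let $S^2\wedge A_+$ be the pushout of the coalgebra maps $\F\leftarrow A\to\F[S^2]\otimes A$. Its underlying complex is $\F\oplus A[2]$, so it is simply connected. Since $\mathfrak F$ commutes with suspension, Theorem \ref{BB} shows that $A$ is solvable if and only if $S^2\wedge A_+$ is the chains on a simply connected $p$-complete space.

If $A$ and $A'$ are solvable, it follows that $S^4\wedge(A\otimes A')_+$ is the chains on a smash product of spaces. So $A\otimes A'$ is solvable. If $A_\bullet$ is a simplicial object in connective solvable coalgebras, then full faithfulness gives a simplicial space $Z_\bullet$ with $S^2\wedge(A_\bullet)_+\simeq\F[Z_\bullet]$. So $S^2\wedge|A_\bullet|_+\simeq\F[|Z_\bullet|]$, and $|A_\bullet|$ is solvable.

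\smallskip

Truncation defines a map $R\to\F[G]$ of monoids in $\cC$. Consider the coalgebra
\[ B=\F\otimes_R\F[G]=\big|R^{\otimes\bullet}\otimes\F[G]\big|, \]
which plays the role of the universal cover. It is solvable by the previous paragraphs. The cofiber of $R\to\F[G]$ is $2$-connective, hence so is the cofiber of $\F=\F\otimes_RR\to B$. Thus $B$ is simply connected. By Theorem \ref{BB}, we have $B\simeq\F[\widetilde X]$ for a simply connected $p$-complete space $\widetilde X$, and the maps $\F\to B\leftarrow\F[G]$ are induced by maps of spaces. By Lemma \ref{standard}(3),
\[ R':=\F\times_B\F[G]\simeq\F[Z], \]
where $Z$ is the fiber of $G\to\widetilde X$. This is a disjoint union of copies of $\Omega\widetilde X$, so it satisfies the hypothesis of Corollary \ref{points}.

It remains to show that $R\simeq R'$. The pullback $R'$ may be formed in left $R$-modules in $\cC$, with trivial actions on $\F$ and $B$. So there is a canonical map of $R$-modules $u\colon R\to R'$ over $\F[G]$. Since pullback along $\F\to B$ preserves colimits,
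\[ \F\otimes_RR'\simeq\F\times_B\big(\F\otimes_R\F[G]\big)\simeq\F. \]
Hence the cofiber $J$ of $u$, taken in $R$-modules in $\D$, is connective and satisfies $\F\otimes_RJ=0$.

The maps to $\F[G]$ make $H_i(R)$ and $H_i(R')$ into $G$-graded vector spaces, on which $G$ acts by translating the grading. The kernel and cokernel of $H_i(u)$ have the same structure, so they are free $\F[G]$-modules. Thus every $H_i(J)$ is a free $\F[G]$-module. If $J$ were non-zero, its lowest non-zero homology group $H_i(J)$ would satisfy
\[ \F\otimes_{\F[G]}H_i(J)\cong H_i(\F\otimes_RJ)=0, \]
which is impossible for a non-zero free module. So $u$ is an equivalence.
\end{proof}

\end{document}
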